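\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\G}{\mathcal{G}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Top}{top}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{A dynamic data structure for vertex sparsifiers in minor-closed classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a meta-theorem for dynamic problems on proper minor-closed classes.
Suppose that a polynomial-time algorithm replaces any graph with $k$ terminals
by an equivalent relabelled minor with $O(k^\beta)$ edges, where $\beta<2$.
Using this algorithm as a black box, we solve the problem under arbitrary
additions and removals of edges within the class, in worst-case time $n^{o(1)}$
per operation. The reduction is deterministic, and it applies to exact,
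approximate and search problems. The main tool is a division of a minor-free
graph in which every member of a prescribed family of disjoint small connected
sets is spread over only logarithmically many pieces.
\end{abstract}

\section{Introduction}

Algorithmic meta-theorems give conditions under which whole families of problems
are easy on sparse graphs. Dvo\v{r}\'ak and T\r{u}ma~\cite{DT} proved such a
theorem for graphs that change over time: in a class with bounded expansion,
induced copies of a fixed graph can be counted in polylogarithmic amortized time
per update. They asked for an extension to first-order logic, and they pointed
to two problems that are not local: maintaining a coloring of a planar graph
with a bounded number of colors, and a dynamic form of Courcelle's theorem.
Both of these have since been solved by separate methods, the first in
\cite{HNW,GG} (with the colors given implicitly, through queries) and the second
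in \cite{KMNPS,Kor}. We look for a general reason why a non-local problem should
be easy to maintain on sparse graphs of unbounded tree-width.

A natural candidate is the existence of \emph{vertex sparsifiers}: a subgraph
attached to the rest of the graph in few vertices can be replaced by a small
equivalent one. For bounded tree-width, this is the basis of the reduction
systems of Arnborg et al.~\cite{ACPS}. For planar graphs, the separator-based
sparsification of Eppstein et al.~\cite{EGIS} turns sparsifiers of linear size
into data structures with update time $O(\sqrt n)$; see also~\cite{GHP}.
Chen et al.~\cite{CGHPS} showed that sparsifiers give much faster algorithms
\emph{offline}, when all updates are known in advance. Their online results need
more, namely a sparsifier to which terminals can be added cheaply.

This extra property has been established by redesigning particular
constructions. Filtser et al.~\cite{FGPP} did so for the planar distance
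emulators of Chang, Krauthgamer and Tan~\cite{CKT}, and obtained
$(1+\eps)$-approximate distances in planar graphs in time $n^{o(1)}$ per
operation. Minimum cuts in planar graphs are treated in~\cite{FGMPP}. The
distance-approximating minors of Chang and Conroy~\cite{CC} exist in every proper
minor-closed class, but the dynamic oracle derived from them in~\cite{CC} is
offline.

We show that no redesign is necessary, as long as the sparsifier is a minor of
subquadratic size. To state this precisely, we need some definitions. The edges
of our graphs carry arbitrary labels, such as lengths or constraints. A
\emph{terminal graph} is a pair $(P,T)$ with $T\subseteq V(P)$, and the vertices
outside $T$ are \emph{inner}. A \emph{rooted minor} of $(P,T)$ is obtained by
deleting edges, contracting edges without identifying two terminals, and
relabelling the remaining edges in any way.

Let $\G$ be a proper minor-closed class and let $n$ be a bound on the number of
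edges. An \emph{$(\alpha,\beta)$-reducer} is an algorithm $R$ that, for $P\in\G$
and $T\subseteq V(P)$, returns a rooted minor $R(P,T)$ with at most
$\alpha(|T|+1)^\beta$ edges, together with the deletions and contractions that
produce it. It runs in time polynomial in the size of $P$, in $\alpha$ and in
$\log n$. A \emph{lifting procedure} for $R$ takes an assignment of values to the
vertices of $R(P,T)$, and within the same time returns an assignment to the
vertices of $P$ that agrees with it on $T$.

Suppose that a graph arises by attaching $P$ to a graph $F$, with each terminal
identified with a vertex of $F$. Distinct terminals may be identified with the
same vertex. Attaching $R(P,T)$ in place of $P$ is an \emph{$R$-replacement}.
A \emph{round} is a set of replacements of edge-disjoint subgraphs.

\begin{thm}\label{thm:main}
Fix a proper minor-closed class $\G$ and a real number $1\le\beta<2$. Let $R$ be
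an $(\alpha,\beta)$-reducer, where $1\le\alpha\le n$. For some
$$Q=2^{O\left((\log n)^{3/4}(\log(\alpha\log n))^{1/4}\right)},$$
there is a data structure representing a graph $G\in\G$ with at most $n$ edges,
with the following operations.
\begin{itemize}
\item Add or remove an edge in time $Q$, provided that the graph stays in $\G$.
\item Given $A\subseteq V(G)$, return in time $(|A|+1)Q$ a graph $G_A$ obtained
from $G$ by $O(\log^2n)$ rounds of $R$-replacements in which no vertex of $A$ is
inner.
\item If $R$ has a lifting procedure, then given an assignment on $G_\emptyset$
and a vertex $v\in V(G)$, return in time $Q$ the value that $v$ receives when the
assignment is lifted through these replacements.
\end{itemize}
All bounds are worst-case, and the data structure is deterministic if $R$ and its
lifting procedure are. The initialization time and the space are at most $nQ$.
\end{thm}

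Thus $Q=n^{o(1)}$ whenever $\alpha=n^{o(1)}$. The theorem makes no assumption on
what the reducer preserves. Whatever it preserves can be read off the small graph
$G_A$, and the bound on the number of rounds controls approximation errors. For
properties of graphs with finitely many labels, even the algorithm $R$ is
unnecessary: the existence of small equivalent minors is enough
(Corollary~\ref{cor:exist}).

The obvious approach is to divide the graph into small pieces, reduce each of
them, and repeat. An update then invalidates one replacement, all replacements
that used its output, and so on. A piece with $s^2$ edges has about $s$ boundary
vertices, so each level shrinks the graph by a factor of about $s$. However, the
$s$ edges of an output may end up in $s$ different pieces of the next level, which
cancels the gain. Our main contribution is a division theorem
(Theorem~\ref{thm:div}) that keeps \emph{every} output within $O(\log n)$ pieces.
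Its pieces are also connected enough for the theorem to be applied again.

Section~\ref{sec:aux} collects the tools that we need. Theorem~\ref{thm:main} is
proved in Section~\ref{sec:ds}. In Section~\ref{sec:app} we illustrate it on a
decision problem, an approximation problem and a search problem.

\section{Definitions and auxiliary results}\label{sec:aux}

Graphs may have loops and parallel edges, which are ignored when we decide
membership in $\G$. Isolated vertices other than terminals and queried vertices
are disregarded, and receive a default value in assignments. We write $\|G\|$ for
the number of edges of $G$, and $f(X)=\sum_{v\in X}f(v)$ for a function $f$ on
vertices. In particular, $\deg(X)$ is the sum of the degrees in $X$. The set of
neighbors of $X$ outside $X$ is $N(X)$, and $N[X]=X\cup N(X)$. We identify a set
of edges with the subgraph that it forms. The \emph{boundary} $\partial P$ of a
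subgraph $P$ consists of the vertices incident both with an edge in $P$ and with
an edge outside $P$.

Fix $h\ge4$ such that $K_h\notin\G$. Hidden constants may depend on $h$, $\beta$
and the polynomial bounding the time of the reducer. Logarithms are binary, and
$\tO$ hides a factor polynomial in $\log n$. We work on a word RAM, and labels
and values occupy $O(1)$ words.

We use three known facts. The first is due to Mader~\cite{Mad}, and the second
can be found in~\cite{Gaj}. The third is the division of Frederickson~\cite{Fre},
built from the separators of Alon, Seymour and Thomas~\cite{AST}.

\begin{thm}\label{thm:known}
Let $G$ be a $K_h$-minor-free graph.
\begin{enumerate}
\item If $G$ is simple, then $\|G\|=O(|V(G)|)$.
\item If $G$ is bipartite with sides $A$ and $B$, then the vertices of $A$ have
$O(|B|+1)$ distinct neighborhoods.
\item For $1\le r\le\|G\|$, the edges of $G$ can be partitioned in polynomial
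time into $O(\|G\|/r)$ subgraphs, each with at most $r$ edges and $O(\sqrt r)$
boundary vertices.
\end{enumerate}
\end{thm}

In the next two lemmas, $\Gamma$ is a simple $K_h$-minor-free graph with $m=O(n)$
vertices, and all numbers are rationals with a common denominator and $O(\log n)$
bits. When vertices have lengths, the length of a path is the sum over all its
vertices. The first lemma is the region growing of Leighton and Rao~\cite{LR}.

\begin{lemma}\label{lem:grow}
Let $c$ and $\ell$ be positive costs and lengths of the vertices of $\Gamma$, let
$\nu=\sum_vc(v)\ell(v)$, and let $\Delta>0$. In time $\tO(m)$ we can find a set
$S$ with $c(S)=O(\nu\log n/\Delta)$, and in each component of $\Gamma-S$ a rooted
spanning tree whose paths to the root have length at most $\Delta$.
\end{lemma}
\begin{proof}
Move the vertices longer than $\Delta/2$ to $S$. In the remaining graph, let
$d(x)$ be the distance of $x$ from a fixed vertex. For $t\ge\Delta/2$, let
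$B_t=\{x:d(x)\le t\}$ and
$$v(t)=\nu/m+\sum_{x\in B_t}c(x)\ell(x)+\sum_{x\in N(B_t)}c(x)\bigl(t-d(x)+\ell(x)\bigr).$$
This function is continuous, lies between $\nu/m$ and $2\nu$, and has right
derivative $c(N(B_t))$. Hence Dijkstra's algorithm reaches a value $t\le\Delta$
with $c(N(B_t))=O(v(t)\log n/\Delta)$. Add $N(B_t)$ to $S$, delete $N[B_t]$, and
repeat. The values $v(t)$ that we use sum to at most $2\nu$.
\end{proof}

We need separators for vertices with costs. The proof below adapts the
reweighting method of Bonnet et al.~\cite{BKLLM}. Finding a clique minor among
random paths goes back to Biswal, Lee and Rao~\cite{BLR}.

\begin{lemma}\label{lem:sep}
There is $\gamma>0$, depending only on $h$, with the following property. Given
positive costs $c$ and non-negative weights $\mu$ of total $W>0$, we can in time
$\tO(m)$ partition $V(\Gamma)$ into sets $A_1$, $A_2$ and $S$ so that no edge
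joins $A_1$ to $A_2$, $\mu(A_i)\le(1-\gamma)W$ for $i=1,2$, and
$$c(S)=O\Bigl(\log n\cdot\sqrt{\textstyle\sum_v c(v)^2}\Bigr).$$
\end{lemma}
\begin{proof}
Let $k=\binom h2$, $\gamma=1/(4k)$ and $\Delta=1/(4k^2)$. Let $K$ be a rational
upper bound on $\sqrt{\sum_vc(v)^2}$ that is within a factor of two. It suffices
to find $S$ such that each component of $\Gamma-S$ has weight at most
$(1-\gamma)W$, since the components can then be grouped greedily, starting with
the heaviest.

For $t=1,\ldots,k$, apply Lemma~\ref{lem:grow} with the lengths
$$\ell_t(v)=c(v)/K+\sum_{i<t}p_i(v),$$
where the functions $p_i$ come from the earlier iterations as follows. If no
component is heavier than $(1-\gamma)W$, we stop. Otherwise, let $T_t$ be the
tree of the heavy component. Let $p_t(v)$ be the probability that a vertex drawn
in proportion to $\mu$ lies in $T_t$ and has $v$ on its path to the root. Each
such path has cost at most $K\Delta$, so $\sum_vc(v)p_t(v)\le K\Delta$. Hence
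$\sum_vc(v)\ell_t(v)\le2K$ in every iteration, and if we stop, then $S$ is cheap
enough.

Suppose that we never stop, and rename the trees as $T_{\{i,j\}}$ for
$1\le i<j\le h$. Draw $x_1,\ldots,x_h$ independently. With probability at least
$1-2k\gamma=1/2$, each $T_{\{i,j\}}$ contains $x_i$ and $x_j$. Let $\pi_{ij}$ be
the path from $x_i$ to the root of $T_{\{i,j\}}$, empty if $x_i$ is not in this
tree. Two of these paths with different first indices and in different trees meet
with probability at most $\Delta$: if we fix the one in the later tree $T_t$,
then the probability is at most its $\ell_t$-length. There are fewer than $2k^2$
such pairs. So for some outcome all the paths are non-empty and all such pairs
are disjoint.

For $i<j$, cut $\pi_{ij}$ just before its first vertex in $\pi_{ji}$. It still
contains $x_i$, because $x_i$ also lies on a path in another tree, which is
disjoint from $\pi_{ji}$. The sets $\bigcup_jV(\pi_{ij})$ are now connected,
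pairwise disjoint and pairwise adjacent. They give a $K_h$ minor, a
contradiction.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $\kappa>0$, and consider a forest with positive vertex weights of total $d$.
There is a set $Z$ of at most $2d/\kappa$ vertices, empty if $d<\kappa$, such that
each component left after deleting $Z$ has weight less than $\kappa$ and at most
two neighbors in $Z$. At most $|Z|$ components have two neighbors in $Z$.
\end{lemma}
\begin{proof}
Root the trees. Repeatedly take a lowest vertex whose remaining subtree has
weight at least $\kappa$, put it in $Z$, and discard the subtree. Then close $Z$
under lowest common ancestors, which at most doubles its size. Each component now
has at most one neighbor above it and at most one below it, and the one below
determines the component.
\end{proof}

\section{Dynamic data structure for sparsifiers}\label{sec:ds}

We begin with two transformations that put the reducer into a convenient form.
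Then we prove the division theorem in three steps, and use it to build a
hierarchy of replacements of which each update destroys only a small part.

\subsection{From subquadratic to linear size}

The following bootstrapping is standard; compare~\cite{CKT,CC}.

\begin{lemma}\label{lem:linear}
For an $(\alpha,\beta)$-reducer $R$ with $\beta<2$, there are
$r=O(\alpha^{2/(2-\beta)})$ and a $(4r,1)$-reducer that consists of $O(\log n)$
rounds of $R$-replacements. It applies $R$ only to graphs with at most $r$ edges.
\end{lemma}
\begin{proof}
While $\|P\|>4r(|T|+1)$, divide $P$ by Theorem~\ref{thm:known}(3). At most $|T|$
of the subgraphs contain a vertex of $T$ outside their boundary. Apply $R$ to each
of the others, with its boundary as the set of terminals. At most
$r|T|+O(\alpha r^{\beta/2-1}\|P\|)$ edges remain, which is at most $\|P\|/2$ for
a suitable $r$.
\end{proof}

A lifting procedure for $R$ gives one for the new reducer. For the rest of this
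section, we therefore assume that $R$ is an $(\alpha,1)$-reducer with
$2\le\log n\le\alpha\le n$, and we aim for $O(\log n)$ rounds.

\subsection{From minors to topological minors}

Deletions can disconnect a piece, and contractions can increase degrees. To avoid
both effects, we record some of these operations by two new labels, \emph{idle}
and \emph{tight}. A graph $H$ that may use them is a \emph{host}. It represents
the graph $[H]$ obtained by identifying the ends of every tight edge and
discarding all idle and tight edges. For a set $T$ of vertices, $[T]$ denotes its
image.

A \emph{core} of a terminal graph $(P,T)$ is a set $X\subseteq V(P)$ that
contains all inner vertices, contains an end of every edge, and induces a
connected subgraph of $P$.

\begin{lemma}\label{lem:host}
Let $P\in\G$ be a host without isolated vertices and let $T\subseteq V(P)$. With
one call to $R$, we can compute in polynomial time a host $P^*$ with the
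following properties.
\begin{enumerate}
\item $P^*$ is obtained from a subgraph of $P$ by suppressing inner vertices of
degree two and relabelling. Every terminal is incident with an edge of $P^*$.
\item $\|P^*\|=O(\alpha(|T|+1))$.
\item The same pairs of terminals are joined by tight paths in $P$ and in $P^*$,
and $[P^*]=R([P],[T])$.
\item If $T\ne\emptyset$ and a core $X$ of $(P,T)$ is given, then $X\cap V(P^*)$
is a core of $(P^*,T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Run $R$ on $([P],[T])$. In $P$, label the deleted edges as idle and the contracted
ones as tight, and give the kept edges their new labels. The resulting host
satisfies (3). Let $Y$ consist of $T$ and the ends of the kept edges. Let $P_1$
be formed by the kept edges and by a minimal forest of tight edges that connects
all pairs of vertices of $Y$ joined by tight paths. For each terminal that has no
edge in $P_1$, add one edge incident with it, labelled as idle. Then $P_1$ still
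satisfies (3), and the set $Y'=N_{P_1}[Y]$ has size $O(\alpha(|T|+1))$.

Suppose that $X$ is given. Since $V(P)\setminus X\subseteq Y$, every component of
$P_1[X\cap V(P_1)]$ meets $Y'$. While there are two or more such components, add
to $P_1$ a shortest path of $P[X]$ between distinct components, labelled as idle.
At most $|Y'|$ paths are added.

Finally, suppress all vertices of degree two outside $Y'$. The two edges at such
a vertex are both tight or both idle, and the new edge inherits their label. This
gives (1)--(3). No neighbor of a terminal is suppressed, so an edge with both ends
outside $X$ would be an edge of $P$. This proves (4).
\end{proof}

Let $P$ be a subgraph of a host $H$ and let $\partial P\subseteq T\subseteq V(P)$.
Substituting $P^*$ for $P$ is called a \emph{step}, with \emph{input} $P$ and
\emph{output} $P^*$. By (1), a step keeps the host in $\G$ and increases no
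degree. By (3), it changes $[H]$ by an $R$-replacement. Here we use the fact that
distinct terminals may be attached to the same vertex, since they may be joined
by a tight path outside $P$. Assignments that are constant along tight edges can
be lifted from $P^*$ to $P$.

\subsection{Lengths}

We first construct a fractional division. The length of a vertex will be the
fraction of a list of divisions in which it is deleted.

In this subsection and the next, $\Gamma$ is a simple $K_h$-minor-free graph with
$m=O(n)$ vertices, none of them isolated, and $s=O(n)$ is a positive integer. We
are given disjoint sets $X\subseteq V(\Gamma)$, called \emph{trees}. Each of them
induces a tree and has $\deg(X)\le s$, and no edge joins two of them. The vertices
outside the trees are \emph{free}.

\begin{lemma}\label{lem:len}
Let $0<\eta\le1$ with $1/\eta=\tO(1)$, and let $M=\lceil s\log(2s)/\eta\rceil$. In
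time $m(s\log n)^{O(1)}$ we can find lengths $\ell\colon V(\Gamma)\to[0,1]$, all
multiples of $1/M$, such that
\begin{enumerate}
\item $\ell(X)\le\eta$ for every tree $X$;
\item $\ell(V(\Gamma))=O(m/s)$; and
\item for every vertex $x$, the set $B(x)$ of vertices joined to $x$ by a path of
length at most $1/2$ satisfies $|B(x)|=\tO(s^2)$ and $\ell(N[B(x)])=\tO(s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $t=1,\ldots,M$, we keep a set $S_t$ and a partition of
$V(\Gamma)\setminus S_t$ into \emph{parts} with no edges between them. Initially
$S_t=\emptyset$ and there is a single part. Let $\ell(v)=|\{t:v\in S_t\}|/M$. For
a tree $X$, write $M\ell(X)=as+b$ with integers $a\ge 0$ and $0\le b<s$, and let
$$\kappa_X=2^a(1+b/s)\ge2^{M\ell(X)/s}.$$
This is the current price of cutting $X$. Let $w(v)=\kappa_X\deg(v)$ for $v\in X$,
and $w(v)=1$ for a free vertex $v$. The \emph{weight} of a part $F$ is
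$$W(F)=w(F)+s\,\ell(F)+s\,|N(F)|.$$
Let $r=(CM\log^2n)^2$ for a large constant $C$. As long as one of the partitions,
say the $t$-th, has a part $F$ of weight $W>r$, we split $F$ as follows. We will
see that $\kappa_X\le2s$ holds throughout.

\smallskip\noindent\emph{The auxiliary graph.}
For each tree $X$ meeting $F$, apply Lemma~\ref{lem:tree} to $\Gamma[X\cap F]$,
with the degrees in $\Gamma$ as weights and with $\kappa=\kappa_X$. Call the
resulting set $Z_X$ and the remaining components \emph{beads}. A bead is
\emph{double} if it has two neighbors in $Z_X$. Every neighbor of a bead is a
free vertex of $F$, or lies in $Z_X$, or lies in $N(F)$.

Take the graph on $N[F]$ formed by the edges with an end in $F$, and contract each
bead. Give cost $1$ to the free vertices of $F$ and to the vertices of $N(F)$.
Give cost $\kappa_X$ to the vertices of $Z_X$ and to the double beads of $X$. Any
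other bead $D$ of $X$ gets cost $\deg(D)<\kappa_X$. The squares of the costs
coming from $X\cap F$ sum to at most
$$2|Z_X|\kappa_X^2+\kappa_X\deg(X\cap F)\le5w(X\cap F),$$
and so all the squared costs sum to at most $5W$.

Let $\mu(x)$ be the contribution to $W(F)$ of the vertex or bead $x$. Since
$\deg(X)\le s$, $\kappa_X\le2s$ and $\ell\le1$, the value $\mu(x)$ is at most $3s$
times the cost of $x$. Lemma~\ref{lem:sep} gives a partition $A_1,A_2,S$ in which
$S$ has cost $\sigma=O(\sqrt W\log n)$.

\smallskip\noindent\emph{The split.}
Let $Y^+$ consist of the members of $S$ that are not beads, all neighbors of the
double beads in $S$, and those neighbors of the other beads in $S$ that lie in no
set $Z_X$. Let $Y=Y^+\cap F$. By the choice of the costs,
\begin{equation}\label{eq:Y}
|Y^+|\le\sigma\qquad\text{and}\qquad\sum_X\kappa_X|Y\cap X|\le2\sigma.
\end{equation}
Add $Y$ to $S_t$. For $i=1,2$, let $F_i$ consist of the vertices of $F\setminus Y$
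represented in $A_i$. A bead in $S$ has at most one neighbor outside $Y^+$. We add
the bead to the set $F_i$ containing this neighbor, or to $F_1$ if there is none.
No edge joins $F_1$ to $F_2$, and we replace $F$ by those of them that are
non-empty. Since $N(F_i)\subseteq Y^+\cup(N(F)\cap A_i)$, the old values of $\ell$
and $w$ give
$$W(F_i)\le\mu(A_i)+\mu(S)+s|Y^+|\le\mu(A_i)+4s\sigma.$$

Now update $\ell$ and $w$. We have $Y\cap X\subseteq Z_X$ and $|Y\cap X|\le s$.
Thus $\kappa_X$ at most doubles, and it grows by at most $2\kappa_X|Y\cap X|/s$.
It does not change if $\kappa_X>s$, because then $Z_X=\emptyset$. Hence
$\kappa_X\le2s$ is preserved, which implies (1). By (\ref{eq:Y}), the update
increases the total weight of the parts of all $M$ partitions by at most
$4M\sigma+s\sigma$.

\smallskip\noindent\emph{The potential.}
Let $\Lambda$ be the sum of $W(F)\log W(F)$ over all parts of all partitions.
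Replacing $W$ by the two numbers $\mu(A_1)$ and $\mu(A_2)$ would decrease
$\Lambda$ by at least $\gamma W$. The additional weight found above is
$O(M\sigma)$ in total, and all weights are $n^{O(1)}$. Therefore, the split
decreases $\Lambda$ by at least
$$\gamma W-O(M\sqrt W\log^2n)\ge\gamma W/2,$$
provided that $C$ is large enough. Initially $\Lambda=O(Mm\log n)$, and $\Lambda$
is never negative. So the process stops, and the weights of all the parts that we
split sum to $O(Mm\log n)$. A split takes time $W(s\log n)^{O(1)}$, which gives
the time bound. Moreover, $|Y|\le\sigma=O(W\log n/\sqrt r)$. Summing over all
splits gives $M\ell(V(\Gamma))=O(m)$, and (2) follows.

At the end, each part $F$ satisfies $|F|\le r$ and
$\ell(N[F])\le\ell(F)+|N(F)|\le r/s$. A path of length at most $1/2$ avoids $S_t$
for at least half of the indices $t$. So each $y\in B(x)$ shares a part with $x$
in at least half of the partitions. Averaging over $t$ gives $|B(x)|\le2r$ and
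$\ell(N[B(x)])\le2r/s$.
\end{proof}

\subsection{From lengths to cells}

A random set $S_t$ cuts each tree rarely, but it may cut some trees many times.
To obtain a guarantee for all of them, we round the lengths using the shifted
distances of Miller, Peng and Xu~\cite{MPX}. The fact that small balls meet few of
the resulting cells was used by Filtser~\cite{Fil}. We add a second, finer shift
to control the boundaries of all cells at once.

Let $J$ and $\tau$ be sufficiently large integers of order $\log n$. Set
$\delta=1/(60(J+1))$ and $\rho=1/20$, and take the lengths from
Lemma~\ref{lem:len} with $\eta=\delta/2$. A vertex $x$ is \emph{short} if
$\ell(x)\le\delta$, and \emph{long} otherwise. Let $d$ be the distance in the
subgraph induced by the short vertices, where an edge $xy$ has length
$(\ell(x)+\ell(y))/2\le\delta$. Any two vertices of the same tree are at distance
at most $\delta/2$. For a short vertex $z$, let $D(z,t)=\{x:d(z,x)\le t\}$, and
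note that $D(z,1/3)\subseteq B(z)$.

\begin{lemma}\label{lem:cells}
In time $m(s\log n)^{O(1)}$ we can partition the short vertices into connected
\emph{cells}, and find a set of \emph{critical} vertices containing all long ones,
so that the following holds.
\begin{enumerate}
\item Each cell has a center $u$ and is contained in $D(u,\rho)$.
\item For every short vertex $x$, the set $D(x,\delta)$ meets at most $\tau$ cells.
\item Every edge of $\Gamma$ that is not inside a cell has a critical end.
\item There are $\tO(m/s)$ critical vertices. For every short vertex $z$, only
$\tO(s)$ of them lie in $N[D(z,1/5)]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an order of the short vertices, and use it to break all ties.

\smallskip\noindent\emph{Coarse shifts.}
We choose $g_u\in\{0,\ldots,J\}$ for each short vertex $u$, and put
$a_u(x)=3\delta g_u-d(u,x)$. Call $u$ a \emph{candidate} of $x$ if
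$a_u(x)\ge\max_{u'}a_{u'}(x)-3\delta$. Since $a_x(x)\ge0$, each candidate satisfies
$d(u,x)\le3\delta(J+1)=\rho$. We want every short vertex to have at most $\tau$
candidates.

First let the $g_u$ be independent, with $\Pr[g_u=j]=2^{-j-1}$ for all $j\ge0$.
Fix $x$. Condition on the set of the $\tau$ vertices with the largest values
$a_u(x)$, and on the shifts of all the other vertices. The $\tau$ remaining shifts
are independent, and each of them is conditioned only on reaching some threshold.
Each exceeds its threshold by at least two with probability $1/4$, and if one of
them does, then none of the other vertices is a candidate. Hence $x$ has more than
$\tau$ candidates with probability at most $(3/4)^\tau$. After we truncate the
shifts at $J$, the expected number of such vertices $x$ is at most
$m(3/4)^\tau+m^22^{-J}<1$.

We fix the shifts by the method of conditional expectations. The event for $x$
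depends on the $\tO(s^2)$ shifts in $D(x,\rho)$, and each shift affects $\tO(s^2)$
events. A conditional probability can be computed exactly in time
$(s\log n)^{O(1)}$: enumerate the maximizer and its shift, and count the other
candidates, which are now independent, by dynamic programming.

\smallskip\noindent\emph{Cells.}
We will choose for each short $u$ a multiple $\theta_u$ of $1/M$ in $[0,\delta)$.
The \emph{center} of $x$ is the vertex $u$ that maximizes
$f_u(x)=a_u(x)+\theta_u$, and a cell is a set of vertices with the same center. By
the triangle inequality, all vertices on a shortest path from $x$ to its center
have this center. So the cells are connected.

Suppose that $d(x,y)\le\delta$ and that $u$ is the center of $y$. For every $u'$,
$$a_u(x)\ge f_u(y)-2\delta\ge f_{u'}(y)-2\delta\ge a_{u'}(x)-3\delta.$$
Thus $u$ is a candidate of $x$, which proves (1) and (2).

A \emph{triple} $(x,u,u')$ consists of a short vertex $x$ with $\ell(x)>0$ and two
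of its candidates $u<u'$. It is \emph{close} if $|f_u(x)-f_{u'}(x)|\le2\ell(x)$.
A vertex is critical if it is long or if it is the first entry of a close triple.
Let $x$ and $y$ be adjacent short vertices with distinct centers, where
$\ell(x)\ge\ell(y)$. Then $0<d(x,y)\le\ell(x)$, and $x$ forms a close triple with
the two centers. This proves (3).

\smallskip\noindent\emph{Fine shifts.}
Let the \emph{price} of a triple $(x,u,u')$ be $5\ell(x)/\delta$. If $\theta_u$ is
fixed, then at most $4M\ell(x)+1\le5M\ell(x)$ of the at least $\delta M$ choices
of $\theta_{u'}$ make the triple close. So for a uniform choice, the price bounds
the probability of being close. Say that the triple is \emph{near} $z$ if
$d(z,x)\le1/4$. By Lemma~\ref{lem:len}, the total price of all triples is
$\tO(m/s)$, and there is $U=\tO(s)$ such that the triples near any one vertex have
total price at most $U/2$.

We choose the fine shifts in order. The choice of $\theta_{u'}$ \emph{decides} the
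triples with last entry $u'$, all of which are near $u'$. Let $e_z$ be the total
price of the decided triples near $z$, let $b_z$ be the number of close ones among
them, and let
$$y_z=2^{(b_z-6e_z)/(3U)}.$$
Consider one choice. Let $b'_z$ and $e'_z$ be the increments of $b_z$ and $e_z$.
Let $b'$ be the number of newly decided close triples, and let $e'\le U/2$ be the
price of all newly decided triples. By Markov's inequality, some choice satisfies
$b'\le3e'$ and $\sum_zy_zb'_z\le2\sum_zy_ze'_z$. The same is true with any
approximations in place of the numbers $y_z$. So by trying all choices, we find
one with
$$b'\le3e'\qquad\text{and}\qquad\sum_zy_zb'_z\le3\sum_zy_ze'_z.$$
Only vertices $z\in D(u',1/3)$ contribute to these sums. Since $2^t\le1+t$ and
$2^{-t}\le1-t/2$ for $0\le t\le1$, the new value of $y_z$ is at most
$y_z(1+b'_z/(3U)-e'_z/U)$. Hence $\sum_zy_z$ never increases, and it stays at most
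$m$. In the end, $b_z\le3U\log m+3U=\tO(s)$ for every $z$, and there are
$\tO(m/s)$ close triples in total.

The short vertices of $N[D(z,1/5)]$ lie in $D(z,1/4)$, so this proves (4) for
short vertices. For long vertices, (4) follows from Lemma~\ref{lem:len}, because
each of them has length greater than $\delta$.
\end{proof}

\subsection{From cells to divisions}

\begin{thm}\label{thm:div}
Let $H$ be a $K_h$-minor-free graph with at most $n$ edges, in which one end of
each edge is designated as its \emph{anchor}. Let $s$ be a positive integer, and
let $\mathcal X$ be a family of disjoint connected vertex sets with
$\deg(X)\le s$ for all $X\in\mathcal X$. In time $\|H\|(s\log n)^{O(1)}$ we can
partition the edges of $H$ into \emph{pieces} so that the following holds, where a
piece $P$ is called \emph{wide} if $|\partial P|\ge h$.
\begin{enumerate}
\item Each piece has $\tO(s^2)$ edges, and $\sum_P(|\partial P|+1)=\tO(\|H\|/s+1)$.
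\item For each $X\in\mathcal X$, the edges anchored in $X$ lie in $O(\log n)$
pieces.
\item Each wide piece $P$ comes with a core $X_P$ of $(P,\partial P)$, and these
cores are pairwise disjoint.
\item For each wide piece $P$,
$$\sum_{P'}\min\{|\partial P'|,\deg_{P'}(X_P)\}=\tO(s),$$
where the sum is over all pieces.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that $s\le2n$. Let $\Gamma$ be the incidence graph of $H$, with
vertex set $V(H)\cup E(H)$. It is $K_h$-minor-free, since $h\ge4$. Each
$X\in\mathcal X$, together with the edges of one of its spanning trees, is a tree
of $\Gamma$ with degree sum at most $3s$, and no edge of $\Gamma$ joins two of
these trees. Apply Lemma~\ref{lem:cells} with $3s$ in place of $s$. The words
short, long and critical now apply to both the vertices and the edges of $H$.

Each cell defines a \emph{group}, which consists of the edges of $H$ in the cell
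and the long edges whose anchor is in the cell. Every remaining edge forms a group
by itself, and empty groups are discarded. A group has $\tO(s^2)$ edges. The
vertices of a set $X\in\mathcal X$ and the short edges incident with them lie
within distance $\delta$ of any vertex of $X$. Hence the edges anchored in $X$ lie
in at most $\tau$ groups. The pieces will be unions of groups, so (2) follows.

\smallskip\noindent\emph{Counting boundary vertices.}
An \emph{incidence} is a pair $(P,v)$, where $P$ is a group and $v\in\partial P$.
For a short vertex $v$, let $k(v)$ be the number of critical elements among $v$
and the edges incident with it. If $k(v)=0$, then all these edges lie in the cell
of $v$, and $v$ has no incidence. Otherwise, the short edges at $v$ lie in at most
$\tau$ groups, and there are at most $k(v)$ long ones. In both cases,
\begin{equation}\label{eq:inc}
\text{$v$ has at most $(\tau+1)k(v)$ incidences.}
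\end{equation}
So the short vertices have $\tO(\|H\|/s)$ incidences in total.

Each group, together with its cell if it has one, is a connected set in $\Gamma$.
These sets are disjoint and contain no long vertex of $H$. Contracting them shows
that the incidences between groups and long vertices form a simple
$K_h$-minor-free bipartite graph $I$.

Consider the groups that have no short boundary vertex. By
Theorem~\ref{thm:known}(2), they have $\tO(\|H\|/s+1)$ distinct boundaries. A
boundary of size at least $h$ belongs to fewer than $h$ of them, since $K_{h,h}$
has a $K_h$ minor. For each boundary of size less than $h$, we take the groups with
this boundary and repeatedly merge two that have fewer than $s$ edges each. The
resulting sets, and all groups that were not merged, are the pieces. Merging does
not change the boundaries of the other groups.

There are $\tO(\|H\|/s+1)$ pieces, and a merged piece has fewer than $h$ boundary
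vertices. Now (1) follows from (\ref{eq:inc}) and from Theorem~\ref{thm:known}(1),
applied to the part of $I$ on the unmerged groups.

\smallskip\noindent\emph{Cores.}
A wide piece $P$ is an unmerged group with more than one edge. So it comes from a
cell $C$ that contains a vertex of $H$. Since $C$ is connected in $\Gamma$, the set
$C\cap V(H)$ is contained in $V(P)$, induces a connected subgraph of $P$, and
contains an end of every edge of $P$. Therefore
$$X_P=(C\cap V(H))\cup(V(P)\setminus\partial P)$$
is a core. The cells are disjoint, and a vertex of $V(P)\setminus\partial P$ lies in
no other piece. This proves (3).

For (4), let $u$ be the center of $C$. Another piece can meet $X_P$ only in $C$.
There are $\tO(s)$ long edges incident with vertices of $C$, so the other pieces
that meet $C$ only through long edges contribute $\tO(s)$ to the sum. Let
$\mathcal N$ consist of $P$ and of the pieces that have a short edge incident with
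a vertex of $C$. Each member of $\mathcal N\setminus\{P\}$ has a boundary vertex in
$C$, and so it is an unmerged group. The cells of the members of $\mathcal N$, and
their short neighbors, lie within distance $3\rho+2\delta\le1/5$ of $u$.

It remains to count the incidences $(P',v)$ with $P'\in\mathcal N$, which we do
using Lemma~\ref{lem:cells}(4). Those in which $v$ is an end of a long edge of $P'$
number $\tO(s)$, since these edges lie in $N[D(u,1/5)]$. Those in which
$v\in D(u,1/5)$ number $\tO(s)$ by (\ref{eq:inc}); in particular,
$|\mathcal N|=\tO(s)$. In all the remaining incidences, $v$ is one of the $\tO(s)$
long vertices in $N[D(u,1/5)]$. There are $\tO(s)$ of them by
Theorem~\ref{thm:known}(1), applied to a subgraph of $I$.
\end{proof}

\subsection{The hierarchy}

\begin{lemma}\label{lem:hier}
There is $q=2^{O(\sqrt{\log n\log\alpha})}$ such that any host $H\in\G$ with at most
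$n$ edges can be preprocessed in time $(\|H\|+1)q$, after which a host $\Top(H)$
can be maintained under additions and removals of edges of $H$ as follows.
\begin{enumerate}
\item Initially $\|\Top(H)\|\le q$. An update of $H$ takes time $q$, and it adds or
removes at most $q$ edges of $\Top(H)$.
\item $\Top(H)$ is obtained from the current host $H$ by $O(\sqrt{\log n})$ rounds
of steps. No edge added since the preprocessing is in the input of any of them.
\item When an assignment is lifted from $\Top(H)$ to $H$, the value of a given
vertex can be computed in time $q$ from the values of at most $q$ vertices of
$\Top(H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a$ be a large constant, and let
$$L=\left\lceil\sqrt{\log n/\log\alpha}\,\right\rceil\qquad\text{and}\qquad
s_i=\lceil\alpha^a\rceil^{i+1}\left\lceil2^{\sqrt{\log n\log\alpha}}\right\rceil.$$
Start with $H_0=H$, arbitrary anchors and $\mathcal X_0=\emptyset$. For
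$0\le i<L$, apply Theorem~\ref{thm:div} to $H_i$, $\mathcal X_i$ and $s_i$. Obtain
$H_{i+1}$ by replacing each piece $P$ by $P^*$, with terminals $\partial P$. These
are the steps of \emph{level} $i$. For each wide piece $P$, put
$X_P\cap V(P^*)$ into $\mathcal X_{i+1}$ and anchor all edges of $P^*$ in it. Anchor
the other edges arbitrarily.

The sets in $\mathcal X_{i+1}$ are disjoint and connected. By Lemma~\ref{lem:host}
and Theorem~\ref{thm:div}(4), the one that comes from $P$ has degree sum at most
$$\sum_{P'}\min\{2\|(P')^*\|,\deg_{P'}(X_P)\}=\tO(\alpha s_i),$$
which is at most $s_{i+1}$. So the construction can continue. By
Theorem~\ref{thm:div}(1), we have $\|H_{i+1}\|\le\alpha^a(\|H_i\|/s_i+1)$, and hence
$\|H_L\|=O(\alpha^a)$.

From now on, the edges and the inner vertices of each output are given new names.
A \emph{successor} of a step is a step whose input contains an edge of its output.
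The \emph{cone} of a step consists of the step itself, its successors, their
successors, and so on. A step with a wide input has $O(\log n)$ successors by
Theorem~\ref{thm:div}(2). Any other step has only $O(\alpha)$ output edges. Hence
each cone has $\alpha^{O(L)}$ steps. We choose $q$ to be a sufficiently large power
of $\alpha^Ls_L$.

We will use the following observation.
\begin{quote}
$(*)$\quad If $v$ is an inner vertex of the input of a step $\sigma$, then $\sigma$
lies in the cone of every step whose output contains $v$.
\end{quote}
Indeed, such an output has an edge at $v$. The step of the next level that uses
this edge is either $\sigma$, or has $v$ as a terminal. In the latter case its
output contains $v$ again, and we continue by induction.

Initially all steps are \emph{active}. When an original edge is removed, we
deactivate the cone of the step whose input contains it. When an edge is added, we
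deactivate, for each of its ends, the cone of the step whose input has this end as
an inner vertex, if there is such a step. Removing an added edge deactivates
nothing. Thus a step with an active successor is always active. The edges of
$\Top(H)$ are the current edges of $H$ and the output edges of the active steps,
except for the input edges of the active steps. Claim (1) follows from the bound on
the cones.

To prove (2), perform the active steps on the current host, level by level. Let
$\sigma$ be active. Its input edges are present when its turn comes, since they are
original edges that were not removed, or outputs of active steps. Let $v$ be an
inner vertex of its input. No added edge is incident with $v$. By $(*)$, all earlier
steps involving $v$ are active, so the edges at $v$ have evolved exactly as they did
during the preprocessing. They all belong to the input of $\sigma$, and so $\sigma$
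is a legal step.

For (3), let $v$ be a vertex of $H$ that is not in $\Top(H)$. Then $v$ is an inner
vertex of the input of an active step $\sigma$. Lift through the active steps in the
cone of $\sigma$, in decreasing order of levels. By $(*)$, each vertex in the output
of one of these steps either lies in $\Top(H)$, or is an inner vertex of an input
that has already been processed.
\end{proof}

\subsection{Proof of the main theorem}

The host $\Top(H)$ grows with the number of updates. We therefore store it
recursively and rebuild it periodically, using the global rebuilding technique of
Overmars~\cite{Ove} to obtain worst-case bounds.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $b=2^{\lceil\sqrt{\log n\log q}\rceil}$ and $n_j=\lceil n/b^j\rceil$. Let $k\ge0$
be the least integer with $n_{k+1}<10q^2$. Then $k\le\sqrt{\log n/\log q}$ and
$n_k\le10q^2b$. We define data structures $\mathcal D_k,\ldots,\mathcal D_0$, where
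$\mathcal D_j$ represents an initially empty host from $\G$ with at most $n_j$ edges.
The structure $\mathcal D_k$ stores its host explicitly, and $\mathcal D_0$ represents
$G$.

For $j<k$, an \emph{instance} of $\mathcal D_j$ consists of the hierarchy of
Lemma~\ref{lem:hier} for its host $H$, and of a structure $\mathcal D_{j+1}$ that
represents $\Top(H)$. We pass the changes of $\Top(H)$ to $\mathcal D_{j+1}$ with the
removals first, so that all intermediate hosts belong to $\G$.

Divide the updates of $\mathcal D_j$ into epochs of length
$p=\lfloor n_{j+1}/(5q)\rfloor\ge2q$. In each epoch one instance is in service, while
the instance for the next epoch is prepared. In the first half of the epoch, we build
the new hierarchy from a copy of the host as it was at the start of the epoch, and we
add the at most $q$ edges of its top to an empty structure $\mathcal D_{j+1}$. In the
second half, we replay the updates of the epoch on the new instance and on the copy,
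at most three at a time. An instance receives at most $2p$ updates, so its top has at
most $q+2pq\le n_{j+1}$ edges, as required.

If this work is spread evenly, then the worst-case update time $t_j$ of
$\mathcal D_j$ satisfies
$$t_j=O(qt_{j+1}+n_jq/p)=O(qt_{j+1}+q^2b).$$
Hence $t_0\le O(q)^{k+2}\,b=2^{O(\sqrt{\log n\log q})}$, which is the claimed bound
$Q$. At most $2^j$ structures $\mathcal D_j$ exist at any time, so the space is at most
$nQ$. We initialize the data structure by adding the edges one at a time.

To answer a query $A$, add an idle loop at each vertex of $A$. Propagate the changes
through the instances in service only, and do no rebuilding. Let $H^*$ be the
resulting host of $\mathcal D_k$. Return $G_A=[H^*]$, and undo all changes to the
memory. The host $H^*$ has at most $n_k+|A|q^k$ edges. By Lemma~\ref{lem:hier}(2), it
arises from $G$ with the added loops by $O(\log n)$ rounds of steps. None of the loops
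is in an input, so no vertex of $A$ is ever inner. Each step changes the represented
graph by a replacement. With Lemma~\ref{lem:linear}, this gives $O(\log^2n)$ rounds
for the original reducer.

Finally, the lifted value of a vertex is computed by applying
Lemma~\ref{lem:hier}(3) recursively to the instances in service. This takes $O(q^k)$
applications.
\end{proof}

Note that the reducer is only ever applied to relabelled minors of graphs that were
represented at some earlier time. If it never contracts or relabels edges, then it is
only applied to their subgraphs, and it need not be defined on other graphs.

\section{Applications}\label{sec:app}

In this section, $Q_0=2^{O((\log n)^{3/4}(\log\log n)^{1/4})}$.

Our first application has a purely combinatorial hypothesis. Let $\Pi$ be a property
of graphs with labels from a finite set that does not depend on isolated vertices. Two
terminal graphs with the same terminals are \emph{$\Pi$-equivalent} if attaching one in
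place of the other never affects $\Pi$.

\begin{cor}\label{cor:exist}
Let $\G$ be a proper minor-closed class and let $\beta<2$. Suppose that every terminal
graph $(P,T)$ with $P\in\G$ has a $\Pi$-equivalent rooted minor with
$O((|T|+1)^\beta)$ edges. Then there is a deterministic data structure that maintains
whether a graph in $\G$ has the property $\Pi$, in worst-case time $Q_0$ per update.
\end{cor}
\begin{proof}
Here the number $r$ in Lemma~\ref{lem:linear} is a constant. So the equivalent minors
needed in that lemma can be stored in a finite table, and we obtain an
$(O(1),1)$-reducer $R$ that preserves $\Pi$. After each update, compute
$R(G_\emptyset,\emptyset)$. It has $O(1)$ edges, and a second table tells us whether
it has the property.
\end{proof}

Next we consider approximation. Chang and Conroy~\cite{CC} proved the following. Let
$P$ be a $K_h$-minor-free graph with $O(n)$ vertices and edge lengths in $[1,\Phi]$,
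and let $T\subseteq V(P)$. Then one can compute in polynomial time a reweighted rooted
minor of size $|T|(\eps^{-1}\log(n\Phi))^{O(1)}$ in which no distance between terminals
decreases, and none increases by more than a factor of $1+\eps$.
Theorem~\ref{thm:main} turns this statement into an online oracle for every proper
minor-closed class, without using anything about the construction.

\begin{cor}
Fix $\eps>0$ and a proper minor-closed class $\G$. For graphs in $\G$ with positive
integer edge lengths at most $\Phi=n^{O(1)}$, edge updates and $(1+\eps)$-approximate
distance queries can be supported in worst-case time $Q_0$.
\end{cor}
\begin{proof}
Assume that $\eps\le1$. Let $\eps'=\eps/(C\log^2n)$ for a large constant $C$, and let
$\zeta=1/\lceil n^2/\eps'\rceil$. The labels are the positive multiples of $\zeta$ up
to $n\Phi$. The reducer applies the theorem above with $\eps'$ after rescaling, rounds
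each length up to a positive multiple of $\zeta$, and caps it at $n\Phi$. It is an
$(\tO(1),1)$-reducer.

Let $d$ be the distance between two vertices that are never inner. Splitting paths at
terminals shows that a round does not decrease $\min\{d,n\Phi\}$, and that it increases
$d$ to at most $(1+\eps')d+\eps'$. An infinite distance stays infinite. A finite
distance between distinct vertices $u$ and $v$ of $G$ lies in $[1,n\Phi]$. Hence their
distance in $G_{\{u,v\}}$ is a $(1+\eps)$-approximation of it.
\end{proof}

Finally, we illustrate lifting on the coloring problem raised in~\cite{DT}. An induced
subgraph $D$ of a simple graph $P$ is \emph{$k$-deletable} if it can be colored from
any lists of sizes at least $k-\deg_P(v)+\deg_D(v)$. Let $k\in\{3,4,5\}$.
Postle~\cite{Pos} proved that for every surface there is a constant $C$ with the
following property. Every graph $P$ in this surface with girth at least $8-k$ and with
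at least $C$ vertices contains at least $|V(P)|/C$ disjoint $k$-deletable subgraphs,
each with at most $C$ vertices.

\begin{cor}
Fix a surface and $k\in\{3,4,5\}$. Consider simple graphs of girth at least $8-k$ that
can be drawn in the surface, with a list of $k$ colors at each vertex. There is a
deterministic data structure that maintains whether the graph can be colored from the
lists and, if so, reports the color of any vertex in one such coloring. Updates and
queries take worst-case time $Q_0$. In particular, it maintains a $5$-coloring of a
planar graph.
\end{cor}
\begin{proof}
Store each list as the label of a loop. While $|V(P)|>C(|T|+1)$, one of Postle's
subgraphs avoids $T$. The reducer finds one by exhaustive search and deletes its
vertices. In the end, $O(|T|+1)$ edges remain. A coloring of the rest extends to the
deleted subgraphs in the reverse order, which is a lifting procedure. Thus replacements
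preserve colorability in both directions. After each update, color the bounded graph
$R(G_\emptyset,\emptyset)$ by exhaustive search, and lift the coloring, if there is
one, to $G_\emptyset$. Color queries are answered by the third operation of
Theorem~\ref{thm:main}.
\end{proof}

\section{Concluding remarks}

Our method stops at the exponent $\beta=2$. In a square grid, the number of edges of
any small subgraph is at most quadratic in the size of its boundary, so a quadratic
reducer need not make any local progress. Exact distances~\cite{KNZ} and directed
reachability~\cite{KW} do require minors of quadratic size in planar graphs, and
Theorem~\ref{thm:main} says nothing about them.

The bound $Q$ is subpolynomial, but it is far from the polylogarithmic bounds
of~\cite{DT}. Can it be replaced by $(\alpha\log n)^{O(1)}$? We lose a factor at every
level of the hierarchy and again at every level of rebuilding, and we do not know
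whether such losses are necessary when the reducer is a black box.

We also require the sparsifier to be a minor, which is used in Lemma~\ref{lem:host}. It
would be interesting to allow arbitrary replacements that respect a drawing in the
plane, and to find a version of the theorem for classes that merely have strongly
sublinear separators.

\end{document}
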